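\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\SM}{\mathcal{M}}
\newcommand{\SN}{\mathcal{N}}
\newcommand{\SO}{\mathcal{O}}
\newcommand{\SX}{\mathcal{X}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\bfD}{\mathbf{D}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\sc Remark}
\newtheorem{example}[theorem]{\sc Example}

\title{A Trace Formula for Holonomic D-modules,\\
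Euler Integrals over Valued Fields\\
and the Formal Structure of Fourier Transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
To an algebraic holonomic D-module we attach a function on the points with values in a valued field. It records the exponential factors and the eigenvalues of the formal monodromies along all curves. We prove an analogue of Grothendieck's trace formula: the function of a direct image is obtained by integration along the fibers with respect to the Euler characteristic. In particular, the Fourier transform of D-modules corresponds to a Fourier transform of functions. This computes, up to semisimplification, the formal structure along curves of the Fourier transform of an arbitrary holonomic D-module in any dimension. We deduce that formal equivalence is preserved by the six operations and determines the characteristic cycle, and we characterize the holonomic D-modules whose Fourier transform is regular.
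\end{abstract}

\section{Introduction}\label{sec:1}

In one variable, Fourier transforms of holonomic D-modules are well understood. By the work of Malgrange \cite{Mal91}, Bloch-Esnault \cite{BE04}, Garc\'ia L\'opez \cite{Gar04} and Sabbah \cite{Sab08}, the formal structure of the transform is computed from that of the original module; see also D'Agnolo-Kashiwara \cite{DK18}. In several variables only special classes have been treated. Ito and Takeuchi \cite{IT20a,IT20b} studied regular holonomic D-modules, and Kudomi and Takeuchi \cite{KT24} studied the monodromies at infinity of their transforms. Takeuchi \cite{Tak22} considered twists of regular modules by the exponential of a rational function, and found that its points of indeterminacy contribute to the transform. He also proposed to extend the theory to all holonomic D-modules.

In this paper we give a formula which applies to every holonomic D-module in every dimension. It computes the exponential factors of the transform together with the eigenvalues of its formal monodromies. It is a special case of a trace formula for arbitrary direct images.

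\medskip
We begin with the conventions. All varieties and D-modules are algebraic over $\CC$, and regularity includes regularity at infinity. Let $\SM$ be a holonomic D-module on $\CC^N_z$. Its Fourier transform $\SM^\wedge$ is the holonomic D-module on $\CC^N_w$ obtained by the substitution $z_i\mapsto-\partial_{w_i}$, $\partial_{z_i}\mapsto w_i$. The basic result on its regularity is the following.

\begin{theorem}[Brylinski \cite{Bry86}, Ito-Takeuchi \cite{IT20b}]\label{th-Bry}
The Fourier transform of a regular holonomic D-module on $\CC^N$ is regular if and only if the solution complex of the module has locally constant cohomology on each $\CC^*$-orbit.
\end{theorem}

Over a finite field, Grothendieck's trace formula turns questions on Fourier transforms of sheaves into computations with functions. We shall construct such a dictionary for D-modules, with a valued field in place of the finite field.

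Let $k$ be the field of Puiseux series in $s$ which are algebraic over $\CC(s)$. It is algebraically closed. Let $K$ be the field of the series in $k((t))$ which are algebraic over $k(t)$. For $z=ct^j+(\text{higher order terms})$ with $c\in k^*$ we set
\begin{equation}
\ord z=j,\qquad v(z)=(j,\ord_s c)\in\ZZ\times\QQ,\qquad v(0)=\infty .
\end{equation}
We order $\ZZ\times\QQ$ lexicographically and identify $\QQ$ with $\{0\}\times\QQ$. Then $v$ is a valuation with residue field $\CC$. Throughout, $L$ stands for $k$ or $K$, and $\oo=\oo_L$ is its valuation ring. Let $\Lambda_L$ be the complex group algebra of $L/\oo$, with basis $\psi(\tau)$ ($\tau\in L/\oo$). Thus $\psi$ is the universal additive character of $L$ trivial on $\oo$, and $\Lambda_k\subset\Lambda_K$.

A differential module over $K$ is a finite-dimensional vector space with commuting actions of the derivations $\partial_s$ and $\partial_t$. In Section \ref{sec:2} we define its trace $\tr V\in\Lambda_K$. The trace is additive and multiplicative, and on the rank one module generated by a symbol $e^\varphi g^a$ it is
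\begin{equation}\label{eq-rank1}
\tr(e^\varphi g^a)=e^{2\pi i a\ord g}\,\psi(\varphi)\qquad(\varphi\in K,\ g\in K^*,\ a\in\CC).
\end{equation}
If $V$ does not depend on $s$, the coefficient of $\psi(\varphi)$ in $\tr V$ is the trace of the formal monodromy on the formal solutions with exponential factor $\varphi$.

\begin{definition}\label{def-Tr}
Let $\SM$ be a holonomic complex on a smooth variety $X$. Its \emph{trace function} $\Tr_\SM:X(K)\to\Lambda_K$ is
\begin{equation}
\Tr_\SM(x)=\sum_j(-1)^{j+\dim X}\tr H^j(\SM_x),
\end{equation}
where $\SM_x$ is the derived tensor product of $\SM$ with $K$ over $\SO_X$.
\end{definition}

This function carries exactly the semisimplified formal types of $\SM$ along all curves (Proposition \ref{prop-curves}). Its restriction to $X(k)$ takes values in $\Lambda_k$ and counts the exponential factors.

The integration that we need is elementary. We call a function $u:L\to\CC$ \emph{constructible} if it is a finite sum $u(z)=\sum_iF_i(v(z-b_i))$, where $b_i\in L$ and the $F_i$ are arbitrary functions. We then set
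\begin{equation}\label{eq-chi}
\int u\,d\chi=\sum_iF_i(\infty).
\end{equation}
So points and balls have measure $1$, and annuli have measure $0$.

\begin{definition}\label{def-int}
Let $u=\sum_\tau u_\tau\psi(\tau)$ be a function from $L$ to $\Lambda_L$. Assume that each $u_\tau$ is constructible and set $\mu(\tau)=\int u_\tau\,d\chi$. We say that $u$ is \emph{integrable} if the following hold.
\begin{enumerate}
\item[(i)] For each $\tau$ there is $\varepsilon\in\QQ_{>0}$ such that $\mu(\tau+\eta)$ has a constant value $\mu(\tau+)$ for $-\varepsilon<v(\eta)<0$.
\item[(ii)] We have $\mu(\tau)=\mu(\tau+)$ for all but finitely many $\tau$.
\end{enumerate}
In this case we set
\begin{equation}
\int_Lu(z)\,dz=\sum_{\tau\in L/\oo}\bigl(\mu(\tau)-\mu(\tau+)\bigr)\psi(\tau).
\end{equation}
\end{definition}

The subtraction expresses that $\psi$ integrates to zero over every ball larger than $\oo$. Integrals over $L^n$ are iterated integrals. To integrate over the $L$-points of a fiber of $f:X\to Y$, we partition $X$ into smooth affine subvarieties, embed each of them in an affine space, extend the function by zero and add up the results. Our main theorem is the following.

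\begin{theorem}\label{th-A}
Let $f:X\to Y$ be a morphism of smooth varieties and $\SM$ a holonomic complex on $X$. For $L=k$ or $K$ and every $w\in Y(L)$ we have
\begin{equation}
\Tr_{\bfD f_*\SM}(w)=\int_{\{x\in X(L)\,\mid\,f(x)=w\}}\Tr_\SM(x)\,dx .
\end{equation}
All the one-variable integrals on the right hand side exist. In particular, the result depends neither on the partition, nor on the embeddings, nor on the order of integration.
\end{theorem}

\begin{theorem}\label{th-B}
For every holonomic D-module $\SM$ on $\CC^N$ and every $w\in L^N$ we have
\begin{equation}\label{eq-FT}
\Tr_{\SM^\wedge}(w)=(-1)^N\int_{L^N}\Tr_\SM(z)\,\psi(-\langle z,w\rangle)\,dz .
\end{equation}
\end{theorem}

For a generic constant point $w$ this gives the rank of $\SM^\wedge$. Along any curve not contained in the singular locus, it gives the exponential factors of $\SM^\wedge$, their multiplicities and the characteristic polynomials of their formal monodromies. Along the other curves it gives the same data for the alternating sum of the derived restriction. No tameness or non-degeneracy is assumed, and points of indeterminacy need no separate treatment (see Example \ref{ex-T}). The formula does not give Stokes matrices or Jordan blocks, which are invisible to traces.

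We call two holonomic complexes \emph{formally equivalent} if they have the same semisimplified formal type along every curve (Definition \ref{def-fe}). Their global monodromies and Stokes data may be quite different.

\begin{theorem}\label{th-C}
Formal equivalence is preserved by direct and inverse images, tensor products, duality and the Fourier transform. Formally equivalent complexes have the same characteristic cycle. In particular, the characteristic cycle and the singular locus of $\SM^\wedge$ depend only on the formal equivalence class of the holonomic D-module $\SM$.
\end{theorem}

This is a counterpart of the results of Saito-Yatagawa \cite{SY16}, Yatagawa \cite{Yat16} and Kato \cite{Kat16} on \'etale sheaves with the same wild ramification. Finally, a change of variables in \eqref{eq-FT} removes the regularity assumption from Theorem \ref{th-Bry}. For $\lambda\in\CC^*$ let $\lambda_*$ be the automorphism $\psi(\tau)\mapsto\psi(\lambda\tau)$ of $\Lambda_L$.

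\begin{theorem}\label{th-D}
Let $\SM$ be a holonomic D-module on $\CC^N$, and let $\lambda\in\CC^*$ be not a root of unity. Then $\SM^\wedge$ is regular if and only if the exponential factors of $\SM$ are homogeneous of degree one, in the sense that
\begin{equation}\label{eq-hom}
\Tr_\SM(\lambda z)=\lambda_*\Tr_\SM(z)\qquad(z\in k^N).
\end{equation}
\end{theorem}

For regular $\SM$, condition \eqref{eq-hom} says that the Euler characteristics of the fibers of $\SM$ are invariant under dilation. For a criterion in the case $N=1$, see \cite{KT23}.

\medskip
Let us describe the origins of Theorem \ref{th-A}. For constant coefficients, Denef-Loeser \cite{DL02} and Nicaise-Sebag \cite{NS07}, building on A'Campo \cite{AC75}, expressed the trace of the monodromy as an Euler characteristic of a set of arcs; see also Hrushovski-Loeser \cite{HL15}. Additive characters and Fourier transforms over valued fields come from Cluckers-Loeser \cite{CL10} and Hrushovski-Kazhdan \cite{HK06}. The difference $\mu(\tau)-\mu(\tau+)$ resembles the multiplicity test of \cite{DK18}. When $Y$ is a point, index formulas are known from \cite{Del70,Xia11,KT25}. Roucairol \cite{Rou07} computed the exponential factors of direct images to a curve of exponentially twisted regular modules, and their monodromies under a genericity assumption. Like her, we isolate one exponential factor by a twist and compute nearby cycles on a resolution; compare Deligne's irregular nearby cycles in \cite[Chapter 14]{Sab13}.

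For irregular coefficients, the points over $\CC((t))$ do not determine the trace of the direct image (Remark \ref{rem-s}). This is the reason for the second variable $s$. In the proof we reduce to fibers of dimension one and take nearby cycles twice, first in $t$ and then in $s$. Besides the standard formalism of D-modules, the main input is the theorem of Kedlaya \cite{Ked10} and Mochizuki \cite{Moc09} for surfaces. We do not use the results of \cite{Tak22}.

\section{Trace Functions of Holonomic D-modules}\label{sec:2}

\subsection{Traces of Differential Modules}

Let $H$ be a complex vector space with an endomorphism $\theta$, and let $a\in\CC$. We call $H$ \emph{$a$-split} if $H=H^{(a)}\oplus H'$, where $\theta-a$ is nilpotent on $H^{(a)}$ and bijective on $H'$. The summands are the kernel and the image of a large power of $\theta-a$. Hence every map commuting with $\theta$ respects them, and $H\mapsto H^{(a)}$ preserves exact sequences of $a$-split spaces.

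Let $F\supset\CC$ be a field. By the Levelt-Turrittin theorem, a differential module $H$ over $F((t))$ is $a$-split for $\theta=t\partial_t$. The space $H^{(a)}$ lies in the regular part, is finite-dimensional over $F$, and commutes with extensions of $F$.

We write $\delta=\partial_s$ and let $\widehat k$ be the field of all Puiseux series in $s$. If a $k$-linear operator $\xi$ commutes with $\delta$, then $\delta$ preserves its generalized eigenspaces. Indeed,
\[
(\xi-c)^{n+1}\delta=\delta(\xi-c)^{n+1}+(n+1)\delta(c)(\xi-c)^n\qquad(c\in k).
\]
If such a space is non-zero and finite-dimensional, then $c\in\CC$, because the trace of a horizontal endomorphism is constant.

Let $W$ be a differential module over $(k,\delta)$. Then $W\otimes\widehat k$ is a successive extension of rank one modules $e^{\beta_j}s^{b_j}$, with $\beta_j\in k/\oo$ and $b_j\in\CC$. We set $\tr W=\sum_j\psi(\beta_j)$.

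Now let $V$ be a differential module over $K$ and $\widehat V=V\otimes k((t))$. For $\alpha\in t^{-1}k[t^{-1}]$ and $a\in\CC$, the space $V_{\alpha,a}=(\widehat V\otimes e^{-\alpha})^{(a)}$ is a differential module over $k$. Its isomorphism class depends only on $\alpha$ and $a\bmod\ZZ$. Noting that $K/\oo_K=t^{-1}k[t^{-1}]\oplus k/\oo_k$, we define
\begin{equation}\label{eq-tr}
\tr V=\sum_{\alpha}\sum_{a\in\CC/\ZZ}e^{2\pi ia}\,\psi(\alpha)\tr V_{\alpha,a}.
\end{equation}
The same definition works over $k((t))$ and $\widehat k((t))$, compatibly with extension of scalars.

\begin{lemma}\label{lem-tr}
The trace is additive and multiplicative. It satisfies \eqref{eq-rank1} and $\tr(W\otimes_kK)=\tr W$. It vanishes on modules obtained by restriction of scalars from a non-trivial finite extension of $K$.
\end{lemma}

\begin{proof}
Additivity and the two formulas follow from the definition. If $V\simeq V\otimes t^{1/d}$ with $d>1$, then $\tr V=e^{2\pi i/d}\tr V$, so $\tr V=0$. The finite extensions of $K$ and of $k((t))$ are obtained by adjoining some $t^{1/d}$. Hence the vanishing applies to restrictions of scalars, and to their tensor products with any module.

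By the Levelt-Turrittin theorem over $k$, the module $\widehat V$ is the direct sum of the modules $e^\alpha\otimes V_{\alpha,a}\otimes_kk((t))$ and of restrictions of scalars, one for each Galois orbit of ramified exponential factors. These summands are stable under $\delta$ and their exponents $a$ are constants. Indeed, after a ramification they are spanned by generalized eigenspaces of $\theta-\theta(\alpha)$, which commutes with $\delta-\delta(\alpha)$. Multiplicativity is clear for the unramified summands, and the others contribute zero.
\end{proof}

\subsection{Good Formal Structures}

Let $\kappa$ be an algebraically closed field of characteristic zero, and let $A$ be $\kappa[[x,y]][1/x]$ or $\kappa[[x,y]][1/xy]$. Let $A'$ be obtained by adjoining $e$-th roots of the inverted variables. An integrable connection $V$ over $A$, relative to $\kappa$, has a \emph{good formal structure} if for some $e$ we have
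\begin{equation}\label{eq-good}
V\otimes A'\simeq\bigoplus_\varphi e^\varphi\otimes(W_\varphi\otimes_\kappa A')
\end{equation}
with the following properties.
\begin{enumerate}
\item[(i)] Each non-zero $\varphi$, and each difference of two distinct ones, is a unit power series divided by a non-constant monomial in the roots of the inverted variables.
\item[(ii)] Each $W_\varphi$ is finite-dimensional and stable under $x\partial_x$ and $y\partial_y$. It is killed by $\partial_y$ if $y$ is not inverted.
\end{enumerate}
Condition (ii) is the normal form of a regular connection. It exists in all coordinates adapted to the polar divisor, and one can arrange that no two eigenvalues of $x\partial_x$, or of $y\partial_y$, differ by a non-zero integer \cite[Section 4]{Ked10}. We set $r_\varphi=\dim W_\varphi$. The summand for $\varphi=0$ descends to a regular direct summand $W\otimes_\kappa A$ of $V$, called the regular part.

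\begin{theorem}[{Kedlaya \cite[Theorem 6.4.1]{Ked10}, Mochizuki \cite{Moc09}}]\label{th-KM}
Consider a meromorphic connection on a smooth algebraic surface over $\kappa$. After finitely many blow-ups of points, the total transform of the polar divisor has simple normal crossings and the connection has a good formal structure at each of its points.
\end{theorem}

Good formal structures are preserved by pull-backs under which the inverted variables become monomials times units.

\subsection{Formal Equivalence}

Every point $x\in X(K)$ factors through the generic point of a smooth surface with \'etale coordinates $s,t$. Since holonomic modules are generically connections, the $H^j(\SM_x)$ are differential modules over $K$. This justifies Definition \ref{def-Tr}. For $f:X\to Y$ set $f^\dagger=\bfD f^*[\dim X-\dim Y]$. Then
\begin{equation}\label{eq-easy}
\Tr_{f^\dagger\SN}=\Tr_\SN\circ f,\qquad
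\Tr_{\SM\overset{D}{\otimes}\SM'}=(-1)^{\dim X}\Tr_\SM\cdot\Tr_{\SM'} .
\end{equation}
If $f$ is a locally closed embedding, then $\Tr_{\bfD f_*\SM}$ is the extension of $\Tr_\SM$ by zero. This follows from the base change theorem \cite[Theorem 1.7.3]{HTT08}.

\begin{definition}\label{def-fe}
Let $C$ be a smooth projective curve, $p\in C$ a point and $C\dashrightarrow X$ a rational map, possibly constant. The derived pull-back of $\SM$ has a class in the Grothendieck group of differential modules over the completion of $\CC(C)$ at $p$. Two holonomic complexes are \emph{formally equivalent} if all these classes agree.
\end{definition}

\begin{proposition}\label{prop-curves}
The complexes $\SM$ and $\SM'$ are formally equivalent if and only if $\Tr_\SM=\Tr_{\SM'}$ on $X(K)$.
\end{proposition}

\begin{proof}
Let $u\in\CC(C)$ be a local parameter at $p$. For each $m\geq1$, the substitution $u=t^m$ embeds $\CC(C)$ in $K$ and gives a point of $X(K)$. A simple module over $\CC((u))$ is determined by the Galois orbit of an exponential factor, say of size $d$, and the scalar $\lambda$ by which the $d$-th power of the formal monodromy acts. For $m=dn$ it contributes $\lambda^n$ to the coefficient of each member of the orbit. The sequences $(\lambda^n)_{n\geq1}$ are linearly independent. Hence the trace function determines the class in Definition \ref{def-fe}.

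Conversely, let $\SM$ and $\SM'$ be formally equivalent and $x\in X(K)$. Factor $x$ through a surface $S$ with $s,t\in\CC(S)\subset K$. After shrinking $S$, the difference of the two pull-backs has the class $[V_+]-[V_-]$ for some connections $V_\pm$. The valuation $\ord$ is divisorial on $\CC(S)$. By Theorem \ref{th-KM} we may choose a normal crossing compactification whose boundary contains the divisors of $s$ and $t$, on which $V_+\oplus V_-$ has good formal structures, and on which the center of $\ord$ is a curve $T$.

The center of $v$ is a point of $T$ at which $s|_T$ vanishes, so it is a crossing point. Let $x_1,x_2\in\CC(S)$ be local equations of $T$ and of the other branch. Then $\ord x_1=1$, $\ord x_2=0$ and $v(x_2)>0$. Substitution extends the inclusion of the local ring to a homomorphism
\[
A=\CC[[x_1,x_2^{1/e}]][1/x_1x_2]\longrightarrow\widehat k((t)).
\]
By \eqref{eq-good}, each $V_\pm\otimes A$ is a successive extension of modules $e^\varphi x_1^ax_2^b$ and of restrictions of scalars from rings $A[x_1^{1/d}]$ with $d>1$. The latter have trace zero, both at $x$ and along the curves $x_2^{1/e}=x_1^n$ with parameter $x_1$. Let $\nu(\varphi,a,b)$ be the virtual multiplicities of the former. By condition (i), distinct $\varphi$ have distinct polar parts on these curves. Formal equivalence therefore gives, for each $\varphi$,
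\[
\sum_{a,b}\nu(\varphi,a,b)\exp\bigl(2\pi i(a+enb)\bigr)=0\qquad(n\geq1).
\]
By linear independence of geometric sequences this holds also for $n=0$. By \eqref{eq-rank1} we obtain $\Tr_\SM(x)=\Tr_{\SM'}(x)$.
\end{proof}

\section{Euler Integrals over Valued Fields}\label{sec:3}

We call a function of the form $F(v(z-b))$ \emph{radial}, and $F(\infty)$ its central value.

\begin{lemma}
The integral \eqref{eq-chi} is well defined.
\end{lemma}

\begin{proof}
Suppose that $\sum_{i=1}^nF_i(v(z-b_i))=0$ with distinct $b_i$. We show $\sum_iF_i(\infty)=0$ by induction on $n$. The case $n=1$ is clear. Otherwise we number the points so that $\gamma=v(b_1-b_2)$ is maximal. Let $B$ be the set of the $z$ with $v(z-b_1)\geq\gamma$ and $v(z-b_i)\leq\gamma$ for all $i\geq2$. The terms with $i\geq2$ are constant on $B$, and hence so is the first term. Since the residue field is infinite, $v(z-b_1)$ takes on $B$ all values in $[\gamma,\infty]$. So $F_1$ is constant on this interval. Then $F_1(v(z-b_1))=F_1(v(z-b_2))$, and we can merge the first two terms.
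\end{proof}

The following properties are immediate from the definitions.

\begin{lemma}\label{lem-int}
\begin{enumerate}
\item[\rm(i)] The integral $\int_L$ is $\Lambda_L$-linear, is invariant under affine changes of variable and commutes with $\lambda_*$. The integral of a function with finite support is the sum of its values.
\item[\rm(ii)] Let $\bar u:k\to\CC$ be constructible and $y=(z-b)/t^j$ with $b\in K$. Set $u(z)=\bar u(y\bmod t)$ if $\ord y\geq0$, and $u(z)=0$ otherwise. Then $u$ is constructible on $K$ and $\int u\,d\chi=\int\bar u\,d\chi$.
\end{enumerate}
\end{lemma}

\begin{example}\label{ex-G}
For $c\in K^*$ and $\lambda\in\CC^*$ we have
\begin{equation}\label{eq-G}
\int_{K^*}\lambda^{\ord z}\psi(cz)\,dz=-\lambda^{-\ord c},\qquad
\int_K\psi(cz^2)\,dz=-(-1)^{\ord c}.
\end{equation}
In the first integral, $\mu(0)=0$ and $\mu(\tau)=\lambda^{\ord(\tau/c)}$ for $\tau\neq0$. In the second, $\mu(0)=1$, and for $\tau\neq0$ the value $\mu(\tau)=1+(-1)^{\ord(\tau/c)}$ is the number of square roots of $\tau/c$ in $K$. In both cases only $\tau=0$ contributes. Up to the cohomological sign, the results are the monodromies of $\Gamma(a)c^{-a}$, where $\lambda=e^{2\pi ia}$, and of $\sqrt{\pi/c}$.
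\end{example}

\section{Nearby Cycles of Connections on Families of Lines}\label{sec:4}

In this section $\kappa$ is $\CC$ or $k$. If $\kappa=\CC$ we omit $\delta$, so that a differential module over $\kappa$ is just a vector space. Let $U$ be a dense open subset of the affine line over the field of algebraic series in $\kappa((t))$. Let $V$ be an integrable connection on $U$, that is, a projective $\SO(U)$-module of finite rank with commuting actions of $\partial_z$, $\partial_t$ and $\delta$. The kernel $H^0(U,V)$ and the cokernel $H^1(U,V)$ of $\partial_z$ are differential modules. We extend scalars to $\kappa((t))$ and shall compute the alternating sum of the $H^i(U,V)^{(a)}$.

The connection $V$ is defined on a surface $\PP^1\times C$ over $\kappa$. By Theorem \ref{th-KM} there is a scheme $\SX$, obtained from $\PP^1_{\kappa[[t]]}$ by blowing up closed points, such that $D=\SX\setminus U$ has simple normal crossings and $V$ has a good formal structure at each closed point. We call $\SX$ a \emph{good model}. Let $\Sigma$ be the set of the crossing points of $D$. For a component $E\simeq\PP^1$ of the special fiber, let $m_E$ be its multiplicity and $E^\circ=E\setminus\Sigma$. Since $D$ is connected and contains the section $z=\infty$, the curve $E^\circ$ is affine.

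\begin{lemma}\label{lem-coord}
Assume that $m_E=1$. Then there is a function $y_E=(z-b_E)/t^j$, with $b_E$ algebraic and $j\in\ZZ$, which defines a birational morphism $\SX\to\PP^1_{\kappa[[t]]}$ contracting exactly the vertical components other than $E$. It is finite on $E^\circ$. A horizontal component of $D$ meeting $E$ is a section $z=b$. It has the local equation $(z-b)/t^j$ if $b\neq\infty$, and $1/y_E$ if $b=\infty$.
\end{lemma}

\begin{proof}
For the original special fiber we take $y_E=z$. Any other component of multiplicity one arises by blowing up a point which lies on a single vertical component $E_0$, of multiplicity one. If this point is $y_{E_0}=c$, we take $y_E=(y_{E_0}-c)/t$. If it is $y_{E_0}=\infty$, we take $y_E=ty_{E_0}$. The morphism is an isomorphism near the points of $E$ lying on no other vertical component. So the point $y_E=\infty$ of $E$ lies on another vertical component or on the section $z=\infty$. The remaining assertions follow because $D$ has normal crossings.
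\end{proof}

We use three kinds of complete rings.
\begin{enumerate}
\item[(a)] For a closed point $p$, let $A_p$ be $\widehat\SO_{\SX,p}$ with the equation of $D$ inverted.
\item[(b)] Let $A_E$ be the ring of the formal completion of $\SX$ along $E^\circ$, with $t$ inverted. By lifting an affine coordinate of $E^\circ$ we write $A_E=\SO(E^\circ)((x))$, where $t=hx^{m_E}$ and $h\in\SO(E^\circ)^*$. If $m_E=1$ we use the lift $y_E$ and take $x=t$.
\item[(c)] For $p\in E\cap\Sigma$, let $A_{p,E}\simeq\kappa((y))((x))$ be the completion of the fraction field of $A_p$ along $E=\{x=0\}$.
\end{enumerate}
The derivations $\partial_z,\partial_t,\delta$ extend by continuity to each of these rings $A$. Let $H^0(A)$ and $H^1(A)$ be the kernel and the cokernel of $\partial_z$ on $V\otimes A$. They are the relative de Rham cohomology groups, and $t\partial_t$ and $\delta$ act on them by the Gauss-Manin connection. By Cartan's formula, these actions can be computed with any lifts of the two derivations, and hence in any coordinates.

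\begin{lemma}\label{lem-patch}
There is an exact sequence of $\SO(U)$-modules, compatible with the derivations,
\begin{equation}\label{eq-patch}
0\longrightarrow\SO(U)\longrightarrow\bigoplus_EA_E\oplus\bigoplus_{p\in\Sigma}A_p\longrightarrow\bigoplus_{p\in E\cap\Sigma}A_{p,E}\longrightarrow0 ,
\end{equation}
where the last sum is over the pairs $(p,E)$.
\end{lemma}

\begin{proof}
This is the usual formal patching sequence. Let $\SX_n$ be the subscheme $t^n=0$, let $D_h$ be the horizontal part of $D$, and set $\mathcal L=\SO(lD_h)$ with $l\geq0$. The scheme $\SX_n\setminus\Sigma$ is affine, and local cohomology at $p$ is unchanged by completion. Hence $\mathrm R\Gamma(\SX_n,\mathcal L)$ is computed by a complex with two terms. The first consists of the sections on $\SX_n\setminus\Sigma$ and on the completions at the points of $\Sigma$. The second consists of the sections on the punctured completions. The transition maps in $n$ are surjective. We pass to the limit by the theorem on formal functions, invert $t$ and let $l\to\infty$. Since $H^1(\mathcal L)$ vanishes on the generic fiber $\PP^1$, we obtain \eqref{eq-patch}.
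\end{proof}

\begin{lemma}\label{lem-bij}
Let $A$ be $A_p$ or $A_{p,E}$, and $A'$ its extension by the roots in \eqref{eq-good}. Let $\varphi\neq0$ occur in \eqref{eq-good}, and let $\xi$ be a $\QQ$-linear combination of $x\partial_x$ and $y\partial_y$ which does not kill the monomial of $\varphi$. Then $\xi-c$ is bijective on $e^\varphi\otimes W_\varphi\otimes A'$ for every $c\in\kappa$.
\end{lemma}

\begin{proof}
The element $g=1/\xi(\varphi)$ lies in the maximal ideal $\mathfrak m$ of the power series ring. Our operator is $g^{-1}(1+gT)$, where $T$ is the action of $\xi-c$ on $W_\varphi\otimes A'$. For $A=A_p$, the operator $T$ preserves every monomial multiple of $W_\varphi\otimes\mathfrak m^n$. So the series $\sum(-gT)^n$ converges to an inverse of $1+gT$. For $A=A_{p,E}$, the same series converges $y$-adically on each graded piece of the $x$-adic filtration. We conclude by completeness.
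\end{proof}

Let $W\otimes A_p$ be the regular part at $p$, with no two eigenvalues differing by a non-zero integer. By Lemma \ref{lem-bij}, the space $W$ is a sum of joint generalized eigenspaces of $x\partial_x$ and $y\partial_y$ on $V\otimes A_p$. Hence it is stable under the lift of $\delta$ which kills $x$ and $y$, and the eigenvalues are constants.

\begin{lemma}\label{lem-cross}
Let $p\in\Sigma$, and let $A$ be $A_p$ or $A_{p,E}$. Then the $H^i(A)$ are $a$-split. The spaces $H^0(A)^{(a)}$ and $H^1(A)^{(a)}$ are finite-dimensional and have the same class in the Grothendieck group of differential modules over $\kappa$.
\end{lemma}

\begin{proof}
Choose coordinates with $t=x^my^n$, where $m\geq1$ and $n\geq0$. Set
\[
\theta=\tfrac1m\,x\partial_x,\qquad\xi=n\,x\partial_x-m\,y\partial_y .
\]
The $H^i(A)$ are the kernel and the cokernel of $\xi$, and $t\partial_t$ acts on them by $\theta$. On each summand with $\varphi\neq0$, one of $\theta-a$ and $\xi$ is bijective by Lemma \ref{lem-bij}. In both cases $\theta-a$ is bijective on the cohomology. This remains true after taking Galois invariants, so we may replace $V\otimes A$ by $W\otimes A$.

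There $\theta$ and $\xi$ act separately on each $x^iy^jW$. Their joint generalized eigenspace $W_1$ for $(a,0)$ is finite-dimensional and stable under $\delta$. It has a complement which is the sum of a part where $\theta-a$ is bijective and a part where $\xi$ is bijective. Hence the $H^i(A)^{(a)}$ are the kernel and the cokernel of the endomorphism $\xi$ of the differential module $W_1$.
\end{proof}

On $A_E$ we use the lift $\theta=x\partial_x/m_E$ of $t\partial_t$, which is $\SO(E^\circ)$-linear. Each derivation of $\SO(E^\circ)$ has a unique continuous lift killing $t$, and this lift commutes with $\theta$.

\begin{lemma}\label{lem-comp}
The module $V\otimes A_E$ is $a$-split, and $V_E^a=(V\otimes A_E)^{(a)}$ is an integrable connection on $E^\circ$. It has the following properties.
\begin{enumerate}
\item[\rm(i)] Its generic fiber is $\bigl(V\otimes\kappa(E)((x))\bigr)^{(a)}$.
\item[\rm(ii)] We have $V_E^{a+1/m_E}\simeq V_E^a\otimes h^{-1/m_E}$.
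\item[\rm(iii)] If $m_E=1$ and a $\kappa((t))$-point $z$ of $U$ reduces to $p\in E^\circ$, then $(V_z)^{(a)}$ is isomorphic to the fiber of $V_E^a$ at $p$, as a differential module over $\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $p\in E^\circ$ write $A_p=\kappa[[y]]((x))$, where $y$ is the translated coordinate of $E^\circ$. Consider the inclusions
\[
V\otimes\kappa(E)((x))\ \subset\ V\otimes\kappa((y))((x))\ \supset\ V\otimes A_p .
\]
All three modules are $a$-split, the last one by \eqref{eq-good} and Lemma \ref{lem-bij}. The module $V\otimes A_E$ consists of the elements of the first which lie in the last for every $p$. It is therefore stable under the projection to the $a$-part and under the inverse of $\theta-a$ on the complement. So it is $a$-split.

Choose a basis of $V$, which is free since $\SO(U)$ is principal. The $a$-part of $V\otimes\kappa(E)((x))$ is finite-dimensional, so its elements are determined by finitely many Laurent coefficients. These coefficients embed $V_E^a$ in a finite $\SO(E^\circ)$-module. Thus $V_E^a$ is coherent, and hence is a connection. As $\theta$ is $\SO(E^\circ)$-linear, the fiber of $V_E^a$ at $p$ is
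\[
\bigl(V\otimes A_p/(y)\bigr)^{(a)}=\bigl(W\otimes\kappa((x))\bigr)^{(a)} .
\]
This has the same dimension as the $a$-part over $\kappa((y))((x))$, which proves (i). Multiplication by $x=(t/h)^{1/m_E}$ gives (ii).

In (iii), the point $z$ is given by a substitution $y\mapsto y(z)\in t\kappa[[t]]$. The summands with $\varphi\neq0$ remain purely irregular. Since $\partial_yW=0$, the regular part pulls back to $W\otimes\kappa((t))$, with actions of $\theta$ and $\delta$ that do not depend on $y(z)$.
\end{proof}

\begin{proposition}\label{prop-near}
In the Grothendieck group of differential modules over $\kappa$ we have
\begin{equation}
\sum_i(-1)^i\bigl[H^i(U,V)^{(a)}\bigr]=\sum_E\sum_i(-1)^i\bigl[H^i(E^\circ,V_E^a)\bigr].
\end{equation}
\end{proposition}

\begin{proof}
Tensor \eqref{eq-patch} with $V$ and apply the snake lemma to $\partial_z$. All six terms of the resulting sequence are $a$-split, so their $a$-parts form an exact sequence. By Lemma \ref{lem-comp} we have $H^i(A_E)^{(a)}=H^i(E^\circ,V_E^a)$. By Lemma \ref{lem-cross} the rings $A_p$ and $A_{p,E}$ contribute zero.
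\end{proof}

\section{The Trace Formula for Direct Images}\label{sec:5}

In this section we prove Theorem \ref{th-A}. The essential case is the following.

\begin{proposition}\label{prop-line}
Let $V$ be an integrable connection on a dense open subset $U$ of $\Aff^1_L$. Then the function $u(z)=\tr V_z$ on $U(L)$, extended by zero to $L$, is integrable, and
\begin{equation}\label{eq-line}
\tr H^0(U,V)-\tr H^1(U,V)=\int_Lu(z)\,dz .
\end{equation}
\end{proposition}

Twisting $V$ by $e^{-\tau}$ with $\tau\in L$ multiplies both $u$ and the left hand side by $\psi(-\tau)$. So it suffices to prove, for every $V$, that $u_0$ is constructible, that $\mu(0+)$ exists, and that $\mu(0)-\mu(0+)$ is the coefficient of $\psi(0)$ on the left hand side.

\begin{proof}[Proof for $L=k$]
The connection $V$ is defined over the algebraic Laurent series in $\sigma=s^{1/n}$ for some $n$. We apply Section \ref{sec:4} with $\kappa=\CC$ and with $\sigma$ in place of $t$.

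\emph{Step 1: choice of the model.} We replace $\sigma$ by a sufficiently divisible root, normalize the model and resolve the resulting singularities of type $A$. This gives a good model with reduced special fiber. We blow up once more the points where the horizontal components meet the special fiber, so that each $E$ meets at most one of them. By Lemma \ref{lem-coord} we can then choose $y_E$ with the following property. For every $p\in E\cap\Sigma$, the function
\[
y=y_E-y_E(p)\qquad(\text{or }y=1/y_E\text{ if }y_E(p)=\infty)
\]
is a local equation of the other branch of $D$ at $p$. For a vertical branch this is automatic, since $y$ vanishes on it and $y|_E$ has a simple zero. We set $x=\sigma/y$ if the other branch is vertical, and $x=\sigma$ if it is horizontal. The points of $U(k)$ reducing to $p$ form, respectively, the set
\begin{equation}\label{eq-tube}
\{0<v(y)<v(\sigma)\}\qquad\text{or}\qquad\{0<v(y)<\infty\}.
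\end{equation}

\emph{Step 2: the cohomological side.} Let $r_E$ be the rank of the regular part along $E^\circ$. For $p\in E\cap\Sigma$, let $\Phi(p,E)$ be the set of the non-zero $\varphi$ at $p$ which have no pole along $E$. Such a $\varphi$ is a unit times $y^{-b_\varphi}$ with $b_\varphi>0$. Set
\[
\iota(p,E)=\sum_{\varphi\in\Phi(p,E)}r_\varphi b_\varphi .
\]
Over $\CC((y^{1/e}))((\sigma^{1/e}))$, the summands with a pole along $E$ are purely irregular in $\sigma$. For the others we have $e^\varphi\simeq e^{\varphi|_E}$. By Lemma \ref{lem-comp} (i), the connection $\bigoplus_{a\in\CC/\ZZ}V_E^a$ therefore has rank $r_E$ and irregularity $\iota(p,E)$ at $p$. We sum Proposition \ref{prop-near} over $a\in\CC/\ZZ$ and apply Deligne's index formula on curves \cite[II.6]{Del70}. We find that the coefficient of $\psi(0)$ on the left hand side of \eqref{eq-line} is
\begin{equation}\label{eq-index}
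\sum_Er_E\,\chi(E^\circ)-\sum_{(p,E)}\iota(p,E).
\end{equation}

\emph{Step 3: the value $\mu(0)$.} If $z\in U(k)$ reduces to $p$, then $u(z)=\sum_\varphi r_\varphi\psi(\varphi(z))$, where the series $\varphi$ at $p$ are evaluated in $\widehat k$. For $\varphi\neq0$ we have $v(\varphi(z))<0$. Hence $u_0$ equals $r_E$ on the set of the points reducing to $E^\circ$. This set is the ball $v(y_E)\geq0$ minus one open ball for each point of $\Aff^1\setminus E^\circ$, so it has measure $\chi(E^\circ)$. Moreover $u_0$ is constant on each set \eqref{eq-tube}, which has measure zero. Thus $u_0$ is constructible, and $\mu(0)$ is the first sum in \eqref{eq-index}.

\emph{Step 4: the value $\mu(0+)$.} Take one integer $e$ for all points, and let $-v(\sigma)/e<v(\eta)<0$. If $\varphi$ has a pole along every vertical component through $p$, then $v(\varphi(z))\leq-v(\sigma)/e$. So only the sets $\Phi(p,E)$ contribute to $u_\eta$. Fix a pair $(p,E)$ and $\varphi\in\Phi(p,E)$. Set $y'=y^{1/e}$, and evaluate $x^{1/e}$ as $\sigma^{1/e}/y'$ or $\sigma^{1/e}$ according to the two cases of Step 1. We can write
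\[
\varphi=Y^{-eb_\varphi},\qquad Y=c\,y'\bigl(1+g(x^{1/e},y')\bigr),
\]
where $c\in\CC^*$ and $g$ is a power series without constant term. The condition $\varphi\in\eta+\oo$ forces $v(y)=-v(\eta)/b_\varphi$, which lies in the range \eqref{eq-tube}. On the corresponding circle, $y'\mapsto y'g$ is a strict contraction. By the contraction principle in the fields $\CC((s^{1/l}))$, the map $y'\mapsto Y$ is a bijective isometry of this circle in $\widehat k$.

The condition on $Y$ defines $eb_\varphi$ disjoint balls, centered at the roots of $Y^{-eb_\varphi}=\eta$. So the condition on $y'\in k$ also defines $eb_\varphi$ disjoint balls, none containing $0$. The residue characteristic is zero, and $y$ is an affine function of $z$ or the inverse of one. Hence $y'\mapsto z$ maps each of these balls bijectively onto a ball. The contribution of the Galois stable set $\Phi(p,E)$ to $u_\eta(z)$ may be averaged over the $e$ choices of $y'$. It is therefore constructible, with integral
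\[
\frac1e\sum_{\varphi\in\Phi(p,E)}r_\varphi\cdot eb_\varphi=\iota(p,E).
\]
Thus $\mu(\eta)$ is the second sum in \eqref{eq-index}, independently of $\eta$.
\end{proof}

\begin{proof}[Proof for $L=K$]
We apply Section \ref{sec:4} with $\kappa=k$. For $a\in\CC/\ZZ$ let $u_{E,a}:E^\circ(k)\to\Lambda_k$ be the trace of the fibers of $V_E^a$. Only finitely many of these functions are non-zero. By the case $L=k$ they are integrable, and so is
\[
u_E=\sum_{a\in\CC/\ZZ}e^{2\pi ia}u_{E,a}.
\]
We use \eqref{eq-tr} for $\alpha=0$, Proposition \ref{prop-near} and the case $L=k$. They show that the terms of the left hand side of \eqref{eq-line} which lie in $\Lambda_k$ add up to
\begin{equation}\label{eq-sumE}
\sum_E\int_{E^\circ(k)}u_E(y)\,dy .
\end{equation}
The module $h^{-1/m_E}$ has trace $1$ at every $k$-point. So $u_{E,a+1/m_E}=u_{E,a}$ by Lemma \ref{lem-comp} (ii), and hence $u_E=0$ if $m_E>1$.

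Now let $\beta\in k/\oo$ and consider the coefficient $u_\beta$. Since $\SX$ is regular, a point $z\in U(K)$ reduces to a smooth point $p$ of the special fiber. This point lies on a component $E$ with $m_E=1$. There are two cases.

If $p\in E^\circ$, then $u_\beta(z)=(u_E)_\beta(p)$ by Lemma \ref{lem-comp} (iii). By Lemmas \ref{lem-coord} and \ref{lem-int} (ii), the restriction of $u_\beta$ to these points is constructible, with integral $\int(u_E)_\beta\,d\chi$.

Otherwise $p$ lies on a horizontal section. With its local equation $y$ from Lemma \ref{lem-coord}, the points reducing to $p$ are those with $0<\ord y<\infty$. Each $\varphi\neq0$ has a pole in $t$ at such a point and does not contribute to $u_\beta$. The regular part at $p$ is a successive extension of modules $W'\otimes t^cy^{c'}$, where $W'$ is a differential module over $k$ and $c,c'\in\CC$. By Lemma \ref{lem-tr}, its trace at $z$ depends only on $\ord y$. So these points contribute a radial function with central value zero.

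Consequently $u_\beta$ is constructible and
\[
\mu(\beta)=\sum_{m_E=1}\int(u_E)_\beta\,d\chi\qquad(\beta\in k/\oo).
\]
Every class $\eta\in K/\oo$ with $-\varepsilon<v(\eta)<0$ lies in $k/\oo$. Hence $\mu(0+)$ exists, and $\mu(0)-\mu(0+)$ is the coefficient of $\psi(0)$ in \eqref{eq-sumE}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-A}]
Let $j_l$ be the inclusions of the pieces of the partition of $X$. In the Grothendieck group we have $[\SM]=\sum_l[\bfD j_{l*}j_l^\dagger\SM]$. Using the graph embeddings of the pieces, we may assume that $f$ is the projection $\Aff^n\times Y\to Y$. By induction we may assume $n=1$.

The point $w$ factors through the generic point of a smooth variety $S$ with \'etale coordinates $s,t$ if $L=K$, and $s$ if $L=k$. By base change we may take $Y=S$, and we may shrink $S$ freely. Then there is a closed subvariety $i:Z\to\Aff^1\times S$, finite and \'etale over $S$, with complement $j$, such that the cohomology modules of $i^\dagger\SM$ and $j^\dagger\SM$ are connections. By additivity it suffices to treat $\SM=\bfD i_*V$ and $\SM=\bfD j_*V$ for a connection $V$.

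In the first case, the fiber of $\bfD f_*\SM$ at $w$ is the direct sum of the fibers of $V$ at the closed points of $Z\times_S\operatorname{Spec}L$. By Lemma \ref{lem-tr} only the $L$-rational points contribute to its trace. So the formula follows from Lemma \ref{lem-int} (i).

In the second case, the fiber of $\bfD f_*\SM$ at $w$ has the cohomology groups $H^i(U,V)$ in degrees $i-1$, where $U$ is the complement of the fiber of $Z$. Since $\dim X=\dim S+1$, the formula is \eqref{eq-line} multiplied by $(-1)^{\dim X}$.
\end{proof}

\begin{remark}\label{rem-s}
The variable $s$ cannot be omitted. Let $X=\{x^2=1+wz^2,\ w\neq0\}$, with the projection $f$ to $w$. Every $\CC((t))$-point of the fiber $w=t$ satisfies $\ord z\geq0$. So $\SO_X$ and $\SO_Xe^z$ have isomorphic pull-backs to all these points. But by Theorem \ref{th-A}, the traces of their direct images at $w=t$ are
\[
2\int_{\ord z\geq0}dz=2\qquad\text{and}\qquad2\int_{\ord z\geq0}\psi(z)\,dz=0 .
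\]
\end{remark}

\section{Fourier Transforms of General Holonomic D-modules}\label{sec:6}

\subsection{The Fourier Transform of Trace Functions}

\begin{proof}[Proof of Theorem \ref{th-B}]
Let $p$ and $q$ be the projections of $\CC^N_z\times\CC^N_w$ to the two factors. By Katz-Laumon \cite{KL85} we have
\[
\SM^\wedge\simeq\bfD q_*\bigl(\bfD p^*\SM\overset{D}{\otimes}\SO e^{-\langle z,w\rangle}\bigr).
\]
By \eqref{eq-rank1} and \eqref{eq-easy}, the trace function of the module in the parentheses is $(-1)^N\Tr_\SM(z)\psi(-\langle z,w\rangle)$. It remains to apply Theorem \ref{th-A} to $q$.
\end{proof}

\begin{example}\label{ex-T}
Let $\SM$ be the exponential D-module on $\CC^2$ of the rational function $(x-y^3)/x$, studied in \cite[Section 6]{Tak22}. For $\xi,\eta\in K^*$ set $r=\eta^3/(27\xi)$ and $n=\ord r$. By Theorem \ref{th-A} we may make algebraic changes of variables. With $y=xu$, Theorem \ref{th-B} gives
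\[
\Tr_{\SM^\wedge}(\xi,\eta)=\int_K\int_{K^*}\psi\bigl(-u^3x^2-(\xi+\eta u)x\bigr)\,dx\,du .
\]
We add and subtract the point $x=0$, integrate in $x$ by \eqref{eq-G} and put $u=\xi/(\eta q)$. This yields
\[
\Tr_{\SM^\wedge}(\xi,\eta)=-1-\int_{K^*}(-1)^{\ord(rq)}\,\psi\Bigl(\frac{27r}4\,q(q+1)^2\Bigr)\,dq .
\]
The critical values of the phase are $0$ and $-r$, and by Hensel's lemma no other $\tau$ contributes.

If $r\notin\oo$, the endpoint $q=0$ and the critical points $q=-1,-1/3$ contribute $-1$, $-1$ and $-\psi(-r)$ to the integral, as in Example \ref{ex-G}. If $r\in\oo$, the phase lies in $\oo$ exactly when $v(rq^3)\geq0$, so $\mu(0)=0$. Counting cube roots gives $\mu(0+)=3$ if $3\mid n$, and $\mu(0+)=0$ otherwise. With $\omega=e^{2\pi i/3}$ we obtain
\begin{equation}
\Tr_{\SM^\wedge}(\xi,\eta)=
\begin{cases}
1+\psi(-r)&(r\notin\oo),\\
\omega^n+\omega^{-n}&(r\in\oo).
\end{cases}
\end{equation}
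Thus $\SM^\wedge$ has rank two. Along $\xi=0$ its exponential factors are $-\eta^3/(27\xi)$ and $0$. The second one is the contribution of the point of indeterminacy found in \cite{Tak22}. We see in addition that both formal monodromies are trivial, and that along $\xi=\infty$ the transform is generically regular, with monodromy eigenvalues $\omega^{\pm1}$.
\end{example}

\subsection{Operations on Formal Equivalence Classes}

\begin{proof}[Proof of Theorem \ref{th-C}]
For direct images, inverse images, tensor products and the Fourier transform, we combine Proposition \ref{prop-curves} with \eqref{eq-easy} and Theorems \ref{th-A} and \ref{th-B}.

For duality we use the D-module version of an observation of Laumon \cite{Lau81}. Let $i$ be the inclusion of a smooth principal hypersurface and $j$ that of its complement. For a holonomic module $\SN$ on the complement, the kernel and the cokernel of $\bfD j_!\SN\to\bfD j_*\SN$ are those of an endomorphism of the unipotent nearby cycles \cite{Bei87}. So the two modules have the same class. Since
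\[
\bfD i_*[i^\dagger\SM]=[\SM]-[\bfD j_*j^\dagger\SM],
\]
it follows that $i^\dagger$ commutes with the duality $\DD$ on Grothendieck groups. By induction the same holds near the generic point of any subvariety. On connections $\DD$ is the usual dual. Hence the class of $\DD\SM$ along any curve is dual to that of $\SM$, and $\DD$ preserves formal equivalence.

Now let $\SM$ and $\SM'$ be formally equivalent. On a curve, the multiplicity of $T_p^*$ in the characteristic cycle of $\SM$ is the rank, plus the irregularity at $p$, plus the Euler characteristic of $i_p^\dagger\SM$. So the characteristic cycles agree if $\dim X=1$.

In general the question is local. After a direct image by a locally closed embedding we may assume that $X$ is a projective space. Write the difference of the characteristic cycles as $\sum_Zn_Z[T_Z^*X]$. After a Veronese embedding, the $Z$ are proper subvarieties containing no lines. Their dual varieties $Z^\vee$ are then distinct hypersurfaces. The Radon transforms of $\SM$ and $\SM'$ are formally equivalent, since they are defined by inverse and direct images. By \cite{Bry86}, applied to the de Rham complexes, their characteristic cycles differ by $\sum_Z\pm n_Z[T^*_{Z^\vee}X^\vee]$ and a multiple of the zero section. A general line in $X^\vee$ is non-characteristic and meets every $Z^\vee$. Restricting to it and using the case of curves, we get $n_Z=0$.
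\end{proof}

\subsection{Regularity of Fourier Transforms}

\begin{lemma}\label{lem-reg}
A holonomic D-module $\SN$ on a smooth variety $Y$ is regular if and only if $\Tr_\SN(w)\in\ZZ\psi(0)$ for all $w\in Y(k)$.
\end{lemma}

\begin{proof}
Inverse images of regular modules are regular \cite[Theorem 6.1.5]{HTT08}. This proves the necessity. Assume that $\SN$ is not regular, and let $Z$ be maximal among the supports of its irregular composition factors. Choose a smooth affine dense open subset $Z^\circ\subset Z$ which avoids the other such supports, and on which the factors with support $Z$ are connections.

One of these connections is not regular. By the definition of regularity through curves \cite[Section 5.3]{HTT08}, it has a non-zero exponential factor $\beta$ at some $w\in Z^\circ(k)$. The regular factors of $\SN$ do not contribute to the coefficient of $\psi(\beta)$ in $\Tr_\SN(w)$. The irregular factors with support $Z$ all contribute with the same sign, and the others vanish at $w$. So this coefficient is not zero.
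\end{proof}

\begin{proof}[Proof of Theorem \ref{th-D}]
Assume \eqref{eq-hom} and let $w\in k^N$. We substitute $\lambda z$ for $z$ in \eqref{eq-FT} and apply Lemma \ref{lem-int} (i) in each variable. This gives
\[
\Tr_{\SM^\wedge}(w)=(-1)^N\int_{k^N}\lambda_*\bigl(\Tr_\SM(z)\psi(-\langle z,w\rangle)\bigr)\,dz=\lambda_*\Tr_{\SM^\wedge}(w).
\]
The trace is a finite sum, while every non-zero element of $k/\oo$ has an infinite orbit under $\lambda$. Hence $\Tr_{\SM^\wedge}(w)\in\ZZ\psi(0)$, and $\SM^\wedge$ is regular by Lemma \ref{lem-reg}.

Conversely, assume that $\SM^\wedge$ is regular. Its Fourier transform is the pull-back of $\SM$ by $z\mapsto-z$. So Theorem \ref{th-B} gives
\[
\Tr_\SM(z)=(-1)^N\int_{k^N}\Tr_{\SM^\wedge}(w)\,\psi(\langle z,w\rangle)\,dw .
\]
By Lemma \ref{lem-reg} the values $\Tr_{\SM^\wedge}(w)$ are fixed by $\lambda_*$. Applying $\lambda_*$ to both sides, we obtain \eqref{eq-hom}.
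\end{proof}

\begin{thebibliography}{HTT08}

\bibitem[AC75]{AC75} N. A'Campo, La fonction z\^eta d'une monodromie, Comment. Math. Helv. 50 (1975).

\bibitem[Bei87]{Bei87} A. Beilinson, How to glue perverse sheaves, in: Lecture Notes in Math. 1289, Springer, 1987.

\bibitem[BE04]{BE04} S. Bloch and H. Esnault, Local Fourier transforms and rigidity for D-modules, Asian J. Math. 8 (2004).

\bibitem[Bry86]{Bry86} J.-L. Brylinski, Transformations canoniques, dualit\'e projective, th\'eorie de Lefschetz, transformations de Fourier et sommes trigonom\'etriques, Ast\'erisque 140--141 (1986).

\bibitem[CL10]{CL10} R. Cluckers and F. Loeser, Constructible exponential functions, motivic Fourier transform and transfer principle, Ann. of Math. 171 (2010).

\bibitem[DK18]{DK18} A. D'Agnolo and M. Kashiwara, A microlocal approach to the enhanced Fourier-Sato transform in dimension one, Adv. Math. 339 (2018).

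\bibitem[Del70]{Del70} P. Deligne, \'Equations diff\'erentielles \`a points singuliers r\'eguliers, Lecture Notes in Math. 163, Springer, 1970.

\bibitem[DL02]{DL02} J. Denef and F. Loeser, Lefschetz numbers of iterates of the monodromy and truncated arcs, Topology 41 (2002).

\bibitem[Gar04]{Gar04} R. Garc\'ia L\'opez, Microlocalization and stationary phase, Asian J. Math. 8 (2004).

\bibitem[HTT08]{HTT08} R. Hotta, K. Takeuchi and T. Tanisaki, D-modules, perverse sheaves, and representation theory, Birkh\"auser, 2008.

\bibitem[HK06]{HK06} E. Hrushovski and D. Kazhdan, Integration in valued fields, in: Algebraic geometry and number theory, Progr. Math. 253, Birkh\"auser, 2006.

\bibitem[HL15]{HL15} E. Hrushovski and F. Loeser, Monodromy and the Lefschetz fixed point formula, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).

\bibitem[IT20a]{IT20a} Y. Ito and K. Takeuchi, On irregularities of Fourier transforms of regular holonomic D-modules, arXiv:1801.07444.

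\bibitem[IT20b]{IT20b} Y. Ito and K. Takeuchi, On some topological properties of Fourier transforms of regular holonomic D-modules, arXiv:1807.09147.

\bibitem[Kat16]{Kat16} H. Kato, Wild ramification and restrictions to curves, arXiv:1611.07642.

\bibitem[KL85]{KL85} N. Katz and G. Laumon, Transformation de Fourier et majoration de sommes exponentielles, Publ. Math. IH\'ES 62 (1985).

\bibitem[Ked10]{Ked10} K. Kedlaya, Good formal structures for flat meromorphic connections, I: surfaces, Duke Math. J. 154 (2010).

\bibitem[KT23]{KT23} K. Kudomi and K. Takeuchi, A Morse theoretical approach to Fourier transforms of holonomic D-modules in dimension one, arXiv:2311.17395.

\bibitem[KT24]{KT24} K. Kudomi and K. Takeuchi, On the monodromies at infinity of Fourier transforms of holonomic D-modules, arXiv:2409.00423.

\bibitem[KT25]{KT25} K. Kudomi and K. Takeuchi, On characteristic cycles of irregular holonomic D-modules, arXiv:2503.10090.

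\bibitem[Lau81]{Lau81} G. Laumon, Comparaison de caract\'eristiques d'Euler-Poincar\'e en cohomologie $l$-adique, C. R. Acad. Sci. Paris 292 (1981).

\bibitem[Mal91]{Mal91} B. Malgrange, \'Equations diff\'erentielles \`a coefficients polynomiaux, Birkh\"auser, 1991.

\bibitem[Moc09]{Moc09} T. Mochizuki, Good formal structure for meromorphic flat connections on smooth projective surfaces, Adv. Stud. Pure Math. 54 (2009).

\bibitem[NS07]{NS07} J. Nicaise and J. Sebag, Motivic Serre invariants, ramification, and the analytic Milnor fiber, Invent. Math. 168 (2007).

\bibitem[Rou07]{Rou07} C. Roucairol, Formal structure of direct image of holonomic D-modules of exponential type, arXiv:math/0604134.

\bibitem[Sab08]{Sab08} C. Sabbah, An explicit stationary phase formula for the local formal Fourier-Laplace transform, arXiv:0706.3570.

\bibitem[Sab13]{Sab13} C. Sabbah, Introduction to Stokes structures, Lecture Notes in Math. 2060, Springer, 2013.

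\bibitem[SY16]{SY16} T. Saito and Y. Yatagawa, Wild ramification determines the characteristic cycle, arXiv:1604.01513.

\bibitem[Tak22]{Tak22} K. Takeuchi, Fourier transforms of irregular holonomic D-modules, singularities at infinity of meromorphic functions and irregular characteristic cycles, arXiv:2211.04113.

\bibitem[Xia11]{Xia11} L. Xiao, Cleanliness and log-characteristic cycles for vector bundles with flat connections, arXiv:1104.1224.

\bibitem[Yat16]{Yat16} Y. Yatagawa, Having the same wild ramification is preserved by the direct image, arXiv:1611.01966.

\end{thebibliography}

\end{document}
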